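\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{On pairs with small product in left-orderable and elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A,B$ be finite subsets of a group $G$, with $1\in A\cap B$, $|A|\ge |B|$ and
$$
|AB|\le |A|+2|B|-3.
$$
We prove that, if $G$ is left-orderable or torsion-free elementary amenable, then
$A\cup B$ generates a cyclic group, unless $|A|=|B|$, equality holds, and the group
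generated is $\z^2$ or the Klein bottle group. The proof applies to all groups whose
generic skew group ring satisfies an invertibility condition. This extends to
non-abelian groups the $(3k-4)$-theorem for distinct summands and the planar case of
an inequality of Ruzsa.
\end{abstract}

\section{Introduction}
\subsection{Context and main result}

For finite non-empty subsets $A,B$ of a group we write
$$
e(A,B)=|AB|-|A|-|B|+1
$$
and call this number the {\it excess} of the pair. Kemperman \cite{Kem} proved that
$e(A,B)\ge 0$ in every torsion-free group. Brailovsky and Freiman \cite{BF} showed
that, for $|A|,|B|\ge 2$, the excess vanishes only for progressions with a common ratio.

In $\z$ such a description persists until the excess is nearly the size of the smaller
set. The following form of Freiman's $(3k-4)$-theorem comes from the work of Lev and
Smeliansky \cite{LS} and Stanchescu \cite{Stan}; see \cite[Chapter 7]{Gry}.

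\begin{theorem}\label{thm:z}
Let $A,B\subset\z$ be finite and non-empty, with $|A|\ge|B|$ and excess $e$. If
$e\le |B|-2$ and $e\le |A|-3$, then $A$ and $B$ lie in arithmetic progressions with
a common difference and with $|A|+e$ and $|B|+e$ terms respectively.
\end{theorem}

The range is limited by two-dimensional sets. Ruzsa \cite{Ruz} proved that
\begin{equation}\label{eq:ruzsa}
|A+B|\ge |A|+2|B|-3
\end{equation}
if $A,B\subset\z^2$, $|A|\ge|B|$ and $A+B$ does not lie on a line. This leads to the
following question.

\begin{problem}\label{pb}
Do Theorem \ref{thm:z} and inequality \eqref{eq:ruzsa} extend to non-abelian
torsion-free groups? Which groups can be generated by a pair with equality in
\eqref{eq:ruzsa}?
\end{problem}

The case $A=B$ of the first question was raised by Freiman, see \cite[Section 6]{Fr}
and \cite[Conjecture 1]{BPS}. For $A=B$ in a group with a two-sided invariant order,
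Freiman, Herzog, Longobardi and Maj \cite{FHLM} answered it, and showed that
$|A^2|\le 3|A|-3$ forces $\gen A$ to be abelian. For one-sided orders, Mohan and Neetu
\cite{MN} treat sets with $|A^2|=3|A|-3$ under additional restrictions.

For two different sets the known bounds are far from \eqref{eq:ruzsa}. Let $1\in A$
and suppose that $\gen A$ is not abelian. Hamidoune, Llad\'o and Serra \cite{HLS}
proved $e(A,B)\ge 2$ for $|B|\ge4$, and Abdollahi and Jafari \cite{AJ} proved
$e(A,B)\ge3$ for $|B|\ge7$ in unique product groups. B\"or\"oczky, P\'alfy and Serra
\cite{BPS} obtained a lower bound on the excess of order $|B|^{1/6}$ in all
torsion-free groups, and of order $|B|^{1/3}$ in unique product groups, a class which
contains the left-orderable ones.

We solve Problem \ref{pb}, for sets of all sizes, in the following class of groups.
Given a group $G$, let $K=\q(\xi_{i,g}: i\ge1,\ g\in G)$ be a field of rational
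functions, on which $G$ acts by $h(\xi_{i,g})=\xi_{i,hg}$. Let
$$
R=R(G)=\bigoplus_{g\in G}Kg,\qquad gk=g(k)g\quad(g\in G,\ k\in K),
$$
be the skew group ring. We call $G$ {\it admissible} if there is a non-zero left
$R$-module $V$ on which every non-zero element of $R$ acts bijectively. Admissible
groups are torsion-free. Left-orderable groups and torsion-free elementary amenable
groups are admissible (Proposition \ref{prop:adm}). The second class includes
Promislow's group, which does not have the unique product property.

\begin{theorem}\label{thm:main}
Let $A,B$ be finite subsets of an admissible group, with $1\in A\cap B$ and
$|A|\ge|B|$. If
$$
|AB|\le |A|+2|B|-3,
$$
then $A$ and $B$ generate the same subgroup $H$, and one of the following holds:
\begin{itemize}
\item[(i)] $H$ is cyclic;
\item[(ii)] $|A|=|B|$, $|AB|=3|A|-3$, and $H$ is isomorphic to $\z^2$ or to the Klein
bottle group $\gen{t,u\mid tut^{-1}=u^{-1}}$.
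\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:prog}
Let $A,B$ be finite non-empty subsets of an admissible group $G$, with $|A|\ge|B|$
and excess $e$. If $e\le|B|-2$ and $e\le|A|-3$, then there are $g,h,r\in G$ with
$$
A\subset\{gr^i: 0\le i<|A|+e\},\qquad B\subset\{r^ih: 0\le i<|B|+e\}.
$$
\end{corollary}

Theorem \ref{thm:main} is best possible. Let $P_n=\{1,u,\ldots,u^{n-1}\}$. If $t,u$
is a basis of $\z^2$, then $A=P_{a-1}\cup\{t\}$ and $B=P_b$ satisfy $|AB|=a+2b-2$
and $|A^2|=3a-3$. In the Klein bottle group, the sets $A=P_{k-1}\cup\{t\}$ and
$B=P_{k-1}\cup\{tu^{k-2}\}$ satisfy
$$
AB=P_{2k-3}\cup tP_{k-1}\cup\{t^2u^{k-2}\}.
$$
Hence both groups in (ii) occur for every size $k\ge3$.

We do not settle Problem \ref{pb} for arbitrary torsion-free groups. By Proposition
\ref{prop:adm}, the conclusion of Theorem \ref{thm:main} can fail in a torsion-free
group $G$ only if the strong Atiyah conjecture over $\q$ fails for a wreath product
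of a free abelian group by $G$.

\subsection{Methodology: reduced pairs, pencils and outline of the paper}

We say that a pair $(A,B)$ with excess $e$ is {\it small} if $1\in A\cap B$ and
$e\le\min(|A|,|B|)-2$. A small pair is {\it reduced} if
\begin{equation}\label{eq:red}
e(A',B)\ge\min(|A'|-1,e)\quad\mbox{and}\quad e(A,B')\ge\min(|B'|-1,e)
\end{equation}
for all non-empty $A'\subset A$ and $B'\subset B$. The proof has three steps.

\begin{itemize}
\item {\bf Step 1}: Shrink one set at a time, keeping the other one fixed, until the
pair is reduced. Being contained in a cyclic group passes back along this chain.
\item {\bf Step 2}: Impose generic linear conditions on the elements of $R$ supported
on $A$, until a space of dimension two (a {\it pencil}) is left. Do the same for $B$.
Each pencil satisfies a relation with coefficients supported on the other set.
\item {\bf Step 3}: Use the two relations to compare the boundaries of large sets with
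respect to $A$ and to $B$, in opposite directions. If the group is not cyclic, this
forces $|A|=|B|=e+2$ and gives a free resolution of length two, from which the group
can be recognised.
\end{itemize}

The scheme of Step 1, which minimises on both sides and then transfers the structure
back, is that of Hamidoune, Serra and Z\'emor \cite{HSZ}, who carry it out with
$k$-atoms in $\z/p\z$. Step 2 is modelled on Castelnuovo's pencil trick for algebraic
curves. Skew group rings with generic coefficients were used by Dicks, in his appendix
to \cite{Fri}, for the Hanna Neumann inequality. The main results we quote are
Stallings' theorem on ends \cite{Sta} and Bowditch's characterisation of virtual
surface groups \cite{Bow}.

Section \ref{sec:ring} collects the facts we need about $R$. The pencils are built in
Section \ref{sec:pencil} and the boundaries are compared in Section \ref{sec:bound}.
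Section \ref{sec:eq} identifies the group in the case of equality, and Section
\ref{sec:main} assembles the proof of Theorem \ref{thm:main}.

\section{The skew group ring}\label{sec:ring}

For $X\subset G$ let $R_X=\bigoplus_{g\in X}Kg=\bigoplus_{g\in X}gK$. This is a left and
a right $K$-space of dimension $|X|$. We write $\tau(r)$ for the coefficient of $1$ in
$r\in R$. The map $(kg)^*=g^{-1}k$ extends to an anti-automorphism of $R$, which
exchanges left and right. Elements of $R^2$ are read as rows or as columns according
to their place in a product. Thus $py=p_1y_1+p_2y_2$ for a row $p$ and a column $y$,
and $R_X^2$ stands for $R_X\times R_X$.

\begin{proposition}\label{prop:adm}
The following groups are admissible:
\begin{itemize}
\item[(i)] subgroups of admissible groups;
\item[(ii)] left-orderable groups;
\item[(iii)] groups $G$ such that $\q[F\wr G]$ embeds in a division ring, where $F$ is
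free abelian of countably infinite rank.
\end{itemize}
A torsion-free group $G$ satisfies (iii) if it is elementary amenable, or if $F\wr G$
satisfies the strong Atiyah conjecture over $\q$.
\end{proposition}

\begin{proof}
Part (i) holds because $R(H)\subset R(G)$ for $H\le G$.

Part (ii) is essentially due to Dubrovin \cite{Dub}; we recall the argument. Fix a left
order on $G$ and let $V$ be the module of formal series $\sum gk_g$ with well-ordered
support. Let $\nu(v)=\min\supp v$ and $\nu(0)=\infty$. Let $r\ne0$ have support $U$.
The map $\phi(g)=\min Ug$ is an increasing bijection of $G$, with inverse
$h\mapsto\max U^{-1}h$, and $\nu(rv)=\phi(\nu(v))$ for $v\neq0$. So $r$ is injective.

Given $w\in V$, consider the series $v$ such that $\phi(g)<\nu(w-rv)$ for all
$g\in\supp v$, and order them by end-extension. The zero series is one of them, and so
is the union of a chain. Take a maximal $v$. If $w\ne rv$, we can extend $v$ by a term
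at $\phi^{-1}(\nu(w-rv))$ which cancels the leading term of $w-rv$. Hence $w=rv$.

For (iii), note that $\q[F\wr G]$ is the subring of $R$ whose coefficients are Laurent
polynomials. Its embedding in a division ring $D$ extends to $R$, and the extension is
injective since denominators can be cleared. Take $V=D$. The last assertion follows from
\cite{KLM} and \cite{Lin} respectively, applied to the torsion-free group $F\wr G$.
\end{proof}

From now on $G$ is admissible and $V$ is a module as in the definition. In particular $R$
has no zero divisors, so $G$ is torsion-free. The second part of the next lemma is
Malcev's classical condition.

\begin{lemma}\label{lem:malcev}
Let $p$ be a non-zero row and $\sigma$ a non-zero column in $R^2$ with $p\sigma=0$.
\begin{itemize}
\item[(i)] The kernel of $p:V^2\to V$ is $\sigma V$.
\item[(ii)] If a row $p'$ and a column $y$ in $R^2$ satisfy $p'\sigma=0$ and $py=0$,
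then $p'y=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Say $p_1\ne0$; then $\sigma_2\ne0$. An element $(v_1,v_2)$ of the kernel is determined by
$v_2$, so it equals $\sigma(\sigma_2^{-1}v_2)$. This gives (i). In (ii) we get
$yV\subset\sigma V$, so $p'y$ acts as zero on $V$.
\end{proof}

Recall that a finitely generated infinite group has one end if and only if
$H^1(G,\q G)=0$. We use this through the following standard consequence.

\begin{lemma}\label{lem:ext}
Suppose that $G$ is finitely generated and has one end. Let $L$ be a right ideal of $R$
of finite codimension as a right $K$-space. Then every homomorphism $\theta:L\to R$ of
right $R$-modules has the form $y\mapsto uy$ with $u\in R$. The same holds with left and
right exchanged.
\end{lemma}

\begin{proof}
The group $G$ acts on the right $K$-linear maps $\psi:R\to R$ by
$(g\psi)(y)=\psi(yg)g^{-1}$. The fixed points are the maps $y\mapsto uy$. The maps which
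vanish on $L$ form a submodule
$$
M=\Hom_K(R/L,R)=\bigoplus_{x\in G}\Hom_K(R/L,xK),
$$
where the second equality uses the finite dimension of $R/L$. As $G$ permutes the summands
regularly, $M$ is a free $\q G$-module. Since $G$ is finitely generated and
$H^1(G,\q G)=0$, we have $H^1(G,M)=0$.

Extend $\theta$ to a right $K$-linear map $\psi$ on $R$. Then $g\mapsto g\psi-\psi$ is a
cocycle with values in $M$. Hence $\psi-\mu$ is a fixed point for some $\mu\in M$, and
it extends $\theta$. The statement for left ideals follows by applying $*$.
\end{proof}

We now introduce the generic linear conditions. For $m\ge1$ put
\begin{align*}
I_m&=\Big\{\sum gk_g\in R:\ \sum \xi_{i,g^{-1}}k_g=0\mbox{ for }1\le i\le m\Big\},\\
J_m&=\Big\{\sum k_gg\in R:\ \sum k_g\xi_{i,g}=0\mbox{ for }1\le i\le m\Big\}.
\end{align*}
The field $K$ is a left $R$-module, and $J_m$ is the annihilator of
$(\xi_{1,1},\ldots,\xi_{m,1})\in K^m$. So $J_m$ is a left ideal and $I_m=J_m^*$ is a
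right ideal. Write $I_m(X)=I_m\cap R_X$ and $J_m(X)=J_m\cap R_X$.

All $m\times m$ minors of the matrix $(\xi_{i,g})_{i\le m,\,g\in G}$ are non-zero.
Therefore $I_m(X)$ and $J_m(X)$ have dimension $|X|-m$ whenever $m\le|X|<\infty$.
By counting dimensions, for finite sets $X,X'$,
\begin{equation}\label{eq:glue}
I_m(X)+I_m(X')=I_m(X\cup X')\quad\mbox{if }|X\cap X'|\ge m.
\end{equation}
For infinite $G$ we also get an isomorphism of left $R$-modules
\begin{equation}\label{eq:quot}
R/J_m\cong K^m.
\end{equation}

\section{The pencils of a reduced pair}\label{sec:pencil}

The following remark transfers information from one set of a small pair to the other.

\begin{lemma}\label{lem:transfer}
If $(A,B)$ is small then $\gen A=\gen B$.
\end{lemma}

\begin{proof}
Let $B_1=B\cap\gen A$, which contains $1$, and let $B_2=B\setminus B_1$. The sets $AB_1$
and $AB_2$ are disjoint. If $B_2\ne\emptyset$, Kemperman's inequality gives
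$|AB|\ge2|A|+|B|-2$, that is $e(A,B)\ge|A|-1$, which is excluded. So $B\subset\gen A$.
The inclusion $A\subset\gen B$ is symmetric.
\end{proof}

{\it Until the end of Section \ref{sec:eq} we fix a reduced pair $(A,B)$ with excess $e$,
sizes $a=|A|\ge3$ and $b=|B|\ge3$, and $G=\gen A=\gen B$.}

Put $I=I_{a-2}$ and $J=J_{b-2}$. The right space $I(A)$ and the left space $J(B)$ have
dimension two. Let $p$ be a row whose entries form a basis of $I(A)$, and let $q$ be a
column whose entries form a basis of $J(B)$. The pair $(B^{-1},A^{-1})$ is also reduced,
so $*$ turns each statement about $p$ into a statement about $q$.

Condition \eqref{eq:red} enters only through the next lemma. Its proof uses Hall's
theorem in the way that is familiar for MDS codes with prescribed zeros \cite{DSY}.

\begin{lemma}\label{lem:span}
We have $pR_B^2=I(AB)$ and $R_A^2\,q=J(AB)$.
\end{lemma}

\begin{proof}
It is enough to prove the first equality, which reads $\sum_{s\in B}I(As)=I(AB)$.
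Let $m=a-2$ and $n=|AB|-m=b+e+1$. Form a matrix $M$ with $n$ rows and with columns indexed
by $AB$, as follows. Choose $e+1$ elements of $B$ and attach two rows to each of them.
Attach one row to each of the other elements. A row attached to $s$ has indeterminate
entries on $As$ and zeros elsewhere, and all these indeterminates are distinct.

Take a non-empty set of rows, and let $B'$ be the set of elements to which they are
attached. By \eqref{eq:red}, the number of these rows is at most
$$
|B'|+\min(|B'|,e+1)\le|B'|+1+e(A,B')=|AB'|-m.
$$
So Hall's condition holds after the deletion of any $m$ columns, and all $n\times n$
minors of $M$ are non-zero. Give the indeterminates values in $\q$ which preserve this
property. Let $N$ be an $m\times|AB|$ matrix whose rows form a basis of the null space
of $M$. A null vector of $M$ with $m$ zero coordinates is zero, so:
\begin{itemize}
\item[(1)] all $m\times m$ minors of $N$ are non-zero.
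\end{itemize}
The rows of $M$ span the null space of $N$, so:
\begin{itemize}
\item[(2)] the null vectors of $N$ supported on one of the sets $As$, $s\in B$, span
a space of dimension $n$.
\end{itemize}
For any matrix satisfying (1), Cramer's rule gives a basis of the null vectors supported
on $As$ which is polynomial in the entries. Thus (2) expresses that some polynomial in the
entries does not vanish. It therefore holds for the matrix of indeterminates
$(\xi_{i,g^{-1}})_{i\le m,\,g\in AB}$, which is the assertion.
\end{proof}

Call a set {\it $B$-connected} if it is connected in the graph on $G$ with edges
$\{y,sy\}$, $s\in B$. Every finite subset of $G$ lies in a finite $B$-connected set.

\begin{lemma}\label{lem:gen}
If $Y$ is finite and $B$-connected then $pR_{BY}^2=I(ABY)$. Consequently $pR^2=I$ and
$R^2q=J$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:span} gives $pR_{By}^2=I(ABy)$ for every $y$. If $y'=sy$ with $s\in B$,
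then $ABy\cap ABy'$ contains $Ay'$, which has $a$ elements. Add the elements of $Y$ one at
a time along a spanning tree and apply \eqref{eq:glue}. Letting $Y$ grow gives $pR^2=I$,
and the statement on $q$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:rel}
There is a non-zero column $\sigma\in R_B^2$ with $p\sigma=0$. The rows $\pi\in R_A^2$
with $\pi q=0$ form a left $K$-space of dimension $a-1-e\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:span}, the right $K$-linear map $\sigma\mapsto p\sigma$ on $R_B^2$ has
rank $b+e+1<2b$. The left $K$-linear map $\pi\mapsto\pi q$ on $R_A^2$ has rank $a+e+1$.
\end{proof}

We fix such a column $\sigma$, and a non-zero row $\pi\in R_A^2$ with $\pi q=0$.

\begin{proposition}\label{prop:ends}
The group $G$ is cyclic or has one end.
\end{proposition}

\begin{proof}
By Stallings' theorem \cite{Sta}, a finitely generated torsion-free group with more than
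one end is cyclic or is a free product $G_1*G_2$ of non-trivial groups. Suppose that
$G=G_1*G_2$. The augmentation ideal of $\q G$ is then $\omega_1\q G\oplus\omega_2\q G$,
where $\omega_i$ is the augmentation ideal of $\q G_i$ (see \cite[Section 4]{Coh}).
Since $R=\q G\otimes_\q K$ as a left $\q G$-module, we get
$$
\Delta:=\Big\{\sum gk_g:\sum k_g=0\Big\}=\omega_1R\oplus\omega_2R .
$$
Put $\xi=\xi_{1,1}$. As $\xi g=g\xi_{1,g^{-1}}$, we have $\xi I\subset\Delta$. For $y\in I$
let $\theta(y)$ be the component of $\xi y$ in $\omega_1R$. This defines a homomorphism
$\theta:I\to R$ of right modules. Each $\omega_iR$ has infinite dimension and $\xi I$ has
finite codimension in $R$, so $\xi I$ meets both summands non-trivially. Hence $\theta$ is
neither zero nor injective.

Let $p'=(\theta(p_1),\theta(p_2))$, so that $\theta(py)=p'y$ for $y\in R^2$. Then
$p'\sigma=0$, and $p'\ne0$ because $I=pR^2$. By Lemma \ref{lem:malcev}(ii), with the roles
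of $p$ and $p'$ exchanged, $p'y=0$ implies $py=0$. So $\theta$ is injective, a
contradiction.
\end{proof}

\section{Comparison of boundaries}\label{sec:bound}

Part (i) of the following lemma says that $|X|-|Z|\le|Z|-|Y|+a-2$. It bounds a boundary
with respect to $A$ by a boundary with respect to $B$, and it comes from the pencil $p$.
Part (ii) will allow us to use the pencil $q$ in the opposite direction.

\begin{lemma}\label{lem:window}
Every finite subset of $G$ lies in a finite set $X$ such that the sets
$$
Z=\{g\in G:Ag\subset X\},\qquad Y=\{g\in G:Bg\subset Z\}
$$
have the following properties:
\begin{itemize}
\item[(i)] $2|Z|-|Y|\ge|X|-(a-2)$;
\item[(ii)] if $u\in R$ and $qu\in R_Z^2$, then $u\in R_Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y_0$ be a non-empty finite $B$-connected set containing the given set, and let
$X_0=ABY_0$. Let $\Gamma$ be the graph on $G$ in which two elements are adjacent when some
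translate $Ag$ contains both. It is connected and locally finite, so the union $W$ of the
finite components of $\Gamma-X_0$ is finite. Put $X=X_0\cup W$. All components of
$\Gamma-X$ are infinite. Since each $Ag$ is a clique of $\Gamma$,
\begin{equation}\label{eq:hole}
Ag\cap W\ne\emptyset\quad\Longrightarrow\quad g\in Z.
\end{equation}

(i) The right $K$-space $pR_Z^2$ lies in $R_X$. It contains $I(X_0)$, by Lemma
\ref{lem:gen} and the inclusion $BY_0\subset Z$. We claim that its coordinate projection to
$R_W$ is onto.

Otherwise a non-zero linear form which involves only the coordinates in $W$ vanishes on
$pR_Z^2$. Such a form can be written $y\mapsto\tau(\varphi y)$ with
$0\ne\varphi\in R_{W^{-1}}$. Then $\tau(\varphi p_1g)=0$ for $g\in Z$, and by
\eqref{eq:hole} the same holds for $g\notin Z$. So $\varphi p_1=0$, which is impossible in
a domain.

The claim gives $\dim pR_Z^2\ge|X_0|-(a-2)+|W|=|X|-(a-2)$. On the other hand, the kernel
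of $y\mapsto py$ on $R_Z^2$ contains $\sigma R_Y$, which has dimension $|Y|$. So
$\dim pR_Z^2\le2|Z|-|Y|$.

(ii) Consider the left $K$-linear form $\ell(r)=\tau(ru)$. Let $z\notin X$. No element of
$A^{-1}z$ lies in $Z$, so $1\notin z^{-1}AZ$. Hence $\ell$ vanishes on $z^{-1}R_A^2\,q$,
which equals $J(z^{-1}AB)$ by Lemma \ref{lem:span}. It follows that there is a vector
$c(z)\in K^{b-2}$ with
$$
\ell(g)=\sum_{i=1}^{b-2}\xi_{i,g}\,c_i(z)\qquad\mbox{for all }g\in z^{-1}AB.
$$
This vector is determined by any $b-2$ of these equations.

If $z,z'\notin X$ both lie in $Ah$, then $z^{-1}AB$ and $z'^{-1}AB$ both contain $h^{-1}B$,
so $c(z)=c(z')$. Thus $c$ is constant on each component of $\Gamma-X$. As $u$ has finite
support, $c(z)=0$ for all but finitely many $z$. The components are infinite, so $c=0$
everywhere.

Now let $g\in\supp u$. Then $\ell(g^{-1})\ne0$, so $g^{-1}\notin z^{-1}AB$ for every
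$z\notin X$. This says that $ABg\subset X$, that is $g\in Y$.
\end{proof}

\begin{proposition}\label{prop:koszul}
Suppose that $G$ has one end. Then
\begin{itemize}
\item[(i)] $\{y\in R^2:\pi y=0\}=qR$;
\item[(ii)] for $X,Z$ as in Lemma \ref{lem:window}, the space $\pi R_Z^2$ has codimension
at most $a-2$ in $R_X$;
\item[(iii)] the right ideal $\pi R^2$ has codimension at most $a-2$ in $R$;
\item[(iv)] $\{\pi'\in R^2:\pi'q=0\}=R\pi$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\pi y=0$. By Lemma \ref{lem:malcev}(ii), every row $\rho$ with $\rho q=0$
satisfies $\rho y=0$. So $\rho q\mapsto\rho y$ is a well defined homomorphism of left
modules from $R^2q=J$ to $R$. By Lemma \ref{lem:ext} it is right multiplication by some
$u\in R$. Taking $\rho=(1,0)$ and $\rho=(0,1)$ gives $y=qu$.

(ii) We have $\pi R_Z^2\subset R_{AZ}\subset R_X$. By (i) and Lemma \ref{lem:window}(ii),
the kernel of $y\mapsto\pi y$ on $R_Z^2$ is contained in $qR_Y$. Hence, by Lemma
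\ref{lem:window}(i),
$$
\dim\pi R_Z^2\ge2|Z|-|Y|\ge|X|-(a-2).
$$

(iii) Any $a-1$ elements of $R$ lie in one of these spaces $R_X$. By (ii) they are
dependent modulo $\pi R^2$.

(iv) Let $\pi'q=0$. By (i), $\pi y\mapsto\pi'y$ is a well defined homomorphism of right
modules from $\pi R^2$ to $R$. By (iii) and Lemma \ref{lem:ext} it is left multiplication
by some $u\in R$, and then $\pi'=u\pi$.
\end{proof}

\begin{proposition}\label{prop:strict}
If $G$ has one end then $e=a-2$.
\end{proposition}

\begin{proof}
Suppose that $e\le a-3$. By Lemma \ref{lem:rel} there is $\pi'\in R_A^2\setminus K\pi$ with
$\pi'q=0$. By Proposition \ref{prop:koszul}(iv) we have $\pi'=u\pi$, where $u\notin K$. So
the support $U$ of $u$ contains an element $s\ne1$.

Let $X,Z$ be as in Lemma \ref{lem:window}. For $y\in R_X$ let $\lambda(y)$ be the part of
$uy$ supported outside $X$. The map $\lambda$ is right $K$-linear. It vanishes on
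$\pi R_Z^2$, because $u\pi R_Z^2=\pi'R_Z^2\subset R_X$. By Proposition
\ref{prop:koszul}(ii), its rank is at most $a-2$.

Let $E=\{z\in X:sz\notin X\}$. For a given $z$, fewer than $2|U|$ other elements $z'$
satisfy $sz\in Uz'$ or $sz'\in Uz$. So we can choose greedily a set $E'\subset E$, with
$|E'|\ge|E|/(2|U|)$, such that $sz\notin Uz'$ for all distinct $z,z'\in E'$. For
$z,z'\in E'$, the support of $\lambda(z')$ then contains $sz$ exactly when $z=z'$. The
vectors $\lambda(z')$, $z'\in E'$, are therefore independent, and
$$
|E|\le2|U|(a-2).
$$
Since $s$ has infinite order, every coset $\gen s z$ which meets $X$ also meets $E$. As $X$
can be chosen to contain any finite set, $\gen s$ has finite index in $G$. Then $G$ has two
ends, a contradiction.
\end{proof}

\section{The case of equality}\label{sec:eq}

We use the following form of the main theorem of Bowditch \cite{Bow}. It incorporates the
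fact that a torsion-free virtual surface group is a surface group \cite{EM}.

\begin{theorem}\label{thm:bow}
Let $H$ be a torsion-free group of type $FP_2$ over $\q$ such that $H^2(H,\q H)$ has
dimension one. Then $H$ is the fundamental group of a closed aspherical surface.
\end{theorem}

\begin{proposition}\label{prop:surface}
If $G$ has one end and $a=b$, then $G$ is $\z^2$ or the Klein bottle group.
\end{proposition}

\begin{proof}
Put $m=a-2\ge1$. By Lemma \ref{lem:gen}, Proposition \ref{prop:koszul}(iv) and
\eqref{eq:quot}, we have an exact sequence of left $R$-modules
\begin{equation}\label{eq:res}
0\longrightarrow R\stackrel{\cdot\pi}{\longrightarrow}R^2
\stackrel{\cdot q}{\longrightarrow}R\longrightarrow K^m\longrightarrow0 .
\end{equation}
The ring $R$ is free as a right $\q G$-module, and $R\otimes_{\q G}\q=K$. Hence
\begin{equation}\label{eq:shapiro}
\Ext^i_R(K,M)=H^i(G,M)
\end{equation}
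for every left $R$-module $M$.

\begin{enumerate}
\item {\it The group $G$ is of type $FP_2$ over $\q$.}

Take an exact sequence $0\to N\to(\q G)^d\to\q G\to\q\to0$ with $d$ finite. Tensor it with
$R$ and take the sum of $m$ copies. Comparing the result with \eqref{eq:res} by Schanuel's
lemma, we see that $R\otimes_{\q G}N$ is finitely generated. By faithful flatness, so is $N$.

\item {\it The space $H^2(G,\q G)$ has dimension one.}

As a left $\q G$-module, $R=\q G\otimes_\q K$. Since $N$ is finitely generated, we have
$H^2(G,R)=H^2(G,\q G)\otimes_\q K$. By \eqref{eq:res} and \eqref{eq:shapiro},
$$
\big(H^2(G,\q G)\otimes_\q K\big)^m\cong\Ext^2_R(K^m,R)\cong R/\pi R^2
$$
as right $K$-spaces. The last space has dimension at most $m$, by Proposition
\ref{prop:koszul}(iii). So $\dim H^2(G,\q G)\le1$.

If this dimension were zero, then $\pi R^2=R$. By Proposition \ref{prop:koszul}(i), the
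injection $u\mapsto qu$ of $R$ into $R^2$ would split. So $\rho q=1$ for some row $\rho$,
and $J=R$, which contradicts \eqref{eq:quot}.

\item {\it The surface given by Theorem \ref{thm:bow} has Euler characteristic zero.}

By \eqref{eq:res} and Lemma \ref{lem:malcev}(i) we have $\Ext^1_R(K^m,V)=0$, so
$H^1(G,V)=0$. Give the surface its standard cell structure with one vertex, $n\ge2$ edges
and one face, and let $g_1,\ldots,g_n\ne1$ be the corresponding generators. Then $H^1(G,V)$
is the middle cohomology of a complex $V\to V^n\to V$, with maps
$$
v\mapsto\big((g_i-1)v\big)_i,\qquad(v_i)_i\mapsto\sum d_iv_i ,
$$
where the $d_i\in\q G$ are not all zero. Say $d_n\ne0$. If $n\ge3$, then, as $d_n$ acts
bijectively, there is a cocycle with $v_1=0$ and $v_2\ne0$. It is not a coboundary, because
$g_1-1$ acts injectively. Hence $n=2$.
\end{enumerate}
The surface is thus the torus or the Klein bottle.
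\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The hypothesis of Theorem \ref{thm:main} says that $(A,B)$ is small, so $\gen A=\gen B$ by
Lemma \ref{lem:transfer}. We prove the following statement, which is unchanged when $(A,B)$
is replaced by $(B^{-1},A^{-1})$, by induction on the excess $e\ge0$.

\medskip
{\it If $(A,B)$ is small and $H=\gen A=\gen B$ is not cyclic, then $|A|=|B|=e+2$ and $H$ is
$\z^2$ or the Klein bottle group.}
\medskip

Let $(A,B)$ be such a pair. Both sets have at least three elements, since $H$ is not cyclic.

\begin{enumerate}
\item Suppose that the pair is not reduced. By symmetry, we may assume that some non-empty
$B'\subset B$ satisfies
$$
e':=e(A,B')<\min(|B'|-1,e).
$$
Choose $s\in B'$. Since $e'\le|B'|-2$ and $e'\le e-1\le|A|-3$, the pair $(A,B's^{-1})$ is
small. The group $\gen A$ is not cyclic, so the induction hypothesis gives $|A|=e'+2$, a
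contradiction. For $e=0$ this case is already excluded by Kemperman's inequality.

\item So the pair is reduced, and by symmetry we may assume $|A|\ge|B|$. The group $H$ is
admissible by Proposition \ref{prop:adm}(i), and we apply Sections \ref{sec:pencil} to
\ref{sec:eq} with $G=H$. By Proposition \ref{prop:ends}, $H$ has one end. Proposition
\ref{prop:strict} gives
$$
e=|A|-2\ge|B|-2\ge e,
$$
so $|A|=|B|=e+2$. Proposition \ref{prop:surface} then identifies $H$.
\end{enumerate}

Finally, $|A|=|B|=e+2$ gives $|AB|=3|A|-3$. This proves Theorem \ref{thm:main}.

\medskip

For Corollary \ref{cor:prog}, choose $g_0\in A$ and $h_0\in B$ and apply Theorem
\ref{thm:main} to $g_0^{-1}A$ and $Bh_0^{-1}$. Case (ii) is excluded because $e\le|A|-3$.
The two sets therefore lie in an infinite cyclic group, where Theorem \ref{thm:z} provides
the required progressions.

\end{document}
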